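\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\db}{db}
\DeclareMathOperator{\hd}{dh}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\res}{res}
\newcommand{\pt}{\widehat{\otimes}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\To}{\longrightarrow}

\begin{document}

\title{Homological dimensions of $C[0,1]$ and of uniform algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46M18, 46J10; Secondary 46H25, 05D10}
\keywords{$C(K)$, global dimension, bidimension, free set}

\begin{abstract}
We prove that the Banach algebra $C[0,1]$ has infinite global dimension and infinite bidimension. The same holds for every separable uniform algebra, except for the algebras $C(K)$ with $K$ countable and of finite height.
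\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a compact Hausdorff space and let $C(K)$ be the Banach algebra of continuous complex functions on $K$. A \emph{uniform algebra} on $K$ is a closed subalgebra of $C(K)$ that contains the constants and separates points. Johnson \cite{Jo} proved that $C(K)$ is amenable, so its continuous Hochschild cohomology with coefficients in a dual bimodule vanishes in all positive degrees. For arbitrary coefficients it is much harder to tell in which degrees there is cohomology. This is measured by the following invariants, see \cite{He2}.

\begin{defn}
Let $A$ be a Banach algebra. The homological dimension $\hd_A X$ of a left Banach $A$-module $X$ is the least $n$ such that $\Ext_A^m(X,\cdot)=0$ for all $m>n$. The global dimension $\dg A$ is the supremum of $\hd_A X$ over all $X$. The bidimension $\db A$ is the least $n$ such that $H^m(A,M)=0$ for all $m>n$ and all Banach $A$-bimodules $M$. The value is $\infty$ if no such $n$ exists.
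\end{defn}

One always has $\dg A\le\db A$. By Helemskii's global dimension theorem \cite{He1,He2}, $\dg C(K)\ge 2$ whenever $K$ is infinite. Moran \cite{Mo} found nonmetrizable spaces $K$ with $\dg C(K)=\infty$. For a topological space $P$, let $P^{(m)}$ be its $m$-th Cantor--Bendixson derivative. We say that $P$ has \emph{finite height} if $P^{(m)}=\emptyset$ for some $m<\omega$, and \emph{infinite height} otherwise. Tabaldyev \cite{Ta} showed that
\begin{equation}\label{tab}
\dg C(K)=\db C(K)=2
\end{equation}
for infinite metrizable $K$ of finite height. For the other metrizable spaces, and above all for $[0,1]$, the computation of these dimensions is an old problem of Helemskii's theory, cf.\ \cite{He2,He3}. We know of no metrizable $K$ for which either number had been shown to exceed $2$. We solve the problem, and we do so for all separable uniform algebras.

\begin{thm}\label{main}
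Let $A$ be a uniform algebra on a compact metrizable space $K$. Then
$$\dg A=\db A=\begin{cases}
0 & \text{if $K$ is finite},\\
2 & \text{if $K$ is infinite and has finite height},\\
\infty & \text{if $K$ has infinite height}.
\end{cases}$$
In particular, both dimensions are infinite for $C[0,1]$ and for the disc algebra.
\end{thm}

In the first two cases $A=C(K)$, so the new case is the third. For the bidimension, metrizability can be dropped.

\begin{thm}\label{bidim}
If the Choquet boundary of a uniform algebra $A$ has infinite height, then $\db A=\infty$. In particular, this holds for $\ell_\infty$, $L_\infty[0,1]$ and $H^\infty$.
\end{thm}

The method is taken from the work of Avil\'es and Marciszewski \cite{AM} on extension operators. They attach a set mapping to a bounded operator, using the fact that a measure is almost supported by a finite set. On a free set of this mapping, the operator is close to a canonical one \cite[Theorem 3.7]{AM}. Free sets also give them lower bounds for norms on spaces of finite height, and the growth of these bounds excludes any operator between balls of a nonseparable Hilbert space. We apply this scheme to the projection that would split the bar resolution. Its values are tensors rather than measures, and the free set consists of levels of a binary tree. The small support comes from the orthogonality of martingale differences, as in the usual energy increment arguments. In our case the canonical form turns out to be impossible, by an acyclic carrier argument. The idea of testing the dimension on a module of bounded functions, with the help of Phillips' lemma, goes back to Helemskii's proof of the global dimension theorem.

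Our arguments leave the following questions unanswered.

\begin{prob}
Does Theorem~\ref{bidim} hold for the global dimension? In particular, is $\dg\ell_\infty=\infty$?
\end{prob}

\begin{prob}
Does the algebra of compact operators on $\ell_2$ have infinite global dimension?
\end{prob}

\section{Preliminaries}

We write $[R]=\{1,\dots,R\}$, and $[R]^n$ for the family of its $n$-element subsets. For $\sigma=\{k_0<\dots<k_r\}$ we put $\partial_j\sigma=\sigma\setminus\{k_j\}$. If $y$ is a sequence, $y|k$ is its initial segment of length $k$.

Let $A$ be a unital Banach algebra and $X$ a unital left Banach $A$-module. The \emph{bar resolution} of $X$ consists of the modules $B_r=A^{\pt(r+1)}\pt X$, $r\ge0$, where $\pt$ is the projective tensor product and $A$ acts on the first factor. Its differential is
\begin{align*}
d(a_0\otimes\dots\otimes a_r\otimes\xi)={}&\sum_{j=0}^{r-1}(-1)^j a_0\otimes\dots\otimes a_ja_{j+1}\otimes\dots\otimes a_r\otimes\xi\\
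&+(-1)^r a_0\otimes\dots\otimes a_{r-1}\otimes a_r\xi .
\end{align*}
The groups $\Ext^n_A(X,Y)$ are the cohomology groups of the complex of bounded module morphisms $B_r\To Y$. When $X=A$, the $B_r$ are bimodules, and the complex of bounded bimodule morphisms $B_r\To M$ computes $H^n(A,M)$. See \cite[Chapter III]{He2}.

\begin{lem}\label{proj}
Let $n\ge2$. If $\hd_AX<n$, then there is a bounded module morphism $\pi:B_{n-1}\To B_{n-1}$ such that
\begin{equation}\label{pi}
d\pi=d\quad\text{on }B_{n-1},\qquad \pi d=0\quad\text{on }B_n.
\end{equation}
If $X=A$ and $\db A<n$, then there is a bounded bimodule morphism $\pi$ satisfying \eqref{pi}.
\end{lem}

\begin{proof}
Let $Y$ be the kernel of $d$ in $B_{n-1}$. The map $d:B_n\To Y$ is an $n$-cocycle, so $d=hd$ for some morphism $h:B_{n-1}\To Y$. Take $\pi=\mathrm{id}-h$.
\end{proof}

Let $A$ be a uniform algebra on $K$. Its \emph{Choquet boundary} $P$ is the set of those $x\in K$ such that, for every neighborhood $U$ of $x$ and every $\eta>0$, there is $u\in A$ with $u(x)=\|u\|=1$ and $|u|\le\eta$ outside $U$. For $A=C(K)$ we have $P=K$. If $K$ is metrizable, then by Bishop's theorems $P$ is the set of peak points of $A$, and every point of $K$ has a representing probability measure carried by $P$, see \cite[Chapter 2]{Br}.

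We denote by $e_x\in\ell_\infty(P)$ the characteristic function of $\{x\}$. Phillips' lemma \cite[Chapter VII]{Di} states that every $weak^*$ null sequence $(\mu_i)$ in $\ell_\infty(P)^*$ satisfies $\sum_x|\mu_i(e_x)|\to0$.

The next lemma will take the place of the free set lemmas of \cite[Section 2]{AM}. By a \emph{frame} we mean an increasing sequence of integers
$$t_0<z_1<t_1<z_2<\dots<z_n<t_n<z_{n+1}.$$
For $j\in[n]$, we say that some frames are \emph{$j$-separated} if they agree in all entries other than $t_{j-1},z_j,t_j$, and their intervals $[t_{j-1},t_j]$ are pairwise disjoint.

\begin{lem}\label{free}
For all $n,N\ge1$ there is $M$ with the following property. Let $L$ be a set of $M$ integers. For each $j\in[n]$, let $\mathcal E_j$ be a family of frames in $L$ which does not contain $N$ frames that are $j$-separated. Then some frame in $L$ belongs to none of the families $\mathcal E_j$.
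\end{lem}

\begin{proof}
Color each frame by the set of those $j$ for which it belongs to $\mathcal E_j$. If $M$ is large, Ramsey's theorem gives a set of $2n+3N$ elements of $L$ in which all frames have the same color. For each $j$, this set contains $N$ frames that are $j$-separated. Hence the color is the empty set.
\end{proof}

\section{Canonical forms on finite trees}

Throughout this section $n\ge2$ is fixed. Given $R$, put $\Omega=\{0,1\}^R$. For $r\ge0$, let $V_r$ be the space of complex functions on $\Omega^{r+2}$, normed as the projective tensor product of $r+2$ copies of $\ell_\infty(\Omega)$. This norm dominates the supremum norm. For $r\ge1$ we define $d:V_r\To V_{r-1}$ by
$$(df)(y_0,\dots,y_r)=\sum_{j=0}^r(-1)^jf(y_0,\dots,y_j,y_j,\dots,y_r).$$
For $\sigma=\{k_0<\dots<k_r\}\subset[R]$, let $c_\sigma\in V_r$ be the characteristic function of the set
$$\{(y_0,\dots,y_{r+1}):\ y_i|k_i=y_{r+1}|k_i\text{ for }i=0,\dots,r\}.$$

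\begin{thm}\label{finite}
For every $C>0$ there is $R=R(n,C)$ such that no family of functions $v_\sigma\in V_{n-1}$, $\sigma\in[R]^n$, satisfies all of the following conditions:
\begin{enumerate}
\item $\|v_\sigma\|\le C$;
\item $dv_\sigma=dc_\sigma$;
\item $\sum_{j=0}^n(-1)^jv_{\partial_j\tau}=0$ for every $\tau\in[R]^{n+1}$;
\item $v_\sigma(y_0,\dots,y_n)=0$ whenever $y_0|\min\sigma\ne y_n|\min\sigma$;
\item if $k=\max\sigma<R$, then $v_\sigma(y_0,\dots,y_n)$ depends only on $y_n$ and on $y_0|(k+1),\dots,y_{n-1}|(k+1)$.
\end{enumerate}
\end{thm}

Two lemmas are needed. The first describes a canonical form for such a family and shows that it cannot occur. The second says that a tensor of bounded norm is sensitive to few levels of the tree.

An \emph{$m$-pattern of order $r$} is a symmetric matrix $q=(q_{ik})_{0\le i,k\le r+1}$ with entries in $\{0,\dots,m\}$ such that
$$q_{ii}=m,\qquad q_{ik}\ge\min(q_{il},q_{lk})\quad\text{for all }i,k,l.$$
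Thus, for each $s\le m$, the condition $q_{ik}\ge s$ is an equivalence relation on the indices. Let $D_jq$ be the pattern obtained by repeating the $j$-th row and column of $q$. If $w$ is a function on the patterns of order $r\ge1$, we define a function $dw$ on the patterns of order $r-1$ by
$$(dw)(q)=\sum_{j=0}^r(-1)^jw(D_jq).$$
As usual, $d^2=0$. For $j\ge1$, let $L_jq$ be the pattern obtained from $q$ by changing to $j-1$ every off-diagonal entry equal to $j$.

Now let $m=n+1$. For $J=\{j_0<\dots<j_r\}\subset[n+1]$, put $\gamma_J(q)=1$ if $q_{i,r+1}\ge j_i$ for $i=0,\dots,r$, and $\gamma_J(q)=0$ otherwise. Directly from the definitions, for $r\ge1$,
\begin{equation}\label{dgamma}
d\gamma_J=\sum_{i=0}^r(-1)^i\gamma_{\partial_iJ}.
\end{equation}
We write $J_j=[n+1]\setminus\{j\}$.

\begin{lem}\label{canon}
There is $\varepsilon>0$, depending only on $n$, such that no functions $w_1,\dots,w_{n+1}$ on the $(n+1)$-patterns of order $n-1$ satisfy all of the following equations with an error of at most $\varepsilon$ at each pattern:
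\begin{itemize}
\item[(a)] $dw_j=d\gamma_{J_j}$;
\item[(b)] $\sum_{j=1}^{n+1}(-1)^jw_j=0$;
\item[(c)] $w_j(q)=0$ if $q_{0n}<\min J_j$;
\item[(d)] $w_j(q)=w_j(L_jq)$.
\end{itemize}
\end{lem}

\begin{proof}
This is a finite system of linear equations, so it suffices to show that it has no exact solution.

Let $p=(p_{ik})_{0\le i<k\le r+1}$ be any array with entries in $\{0,\dots,n+1\}$. Put $m_p(q)=1$ if $q_{ik}\ge p_{ik}$ for all $i<k$, and $m_p(q)=0$ otherwise. Let $\hat p_{ik}$ be the maximum, over all paths from $i$ to $k$, of the least entry of $p$ along the path. Then $\hat p$ determines a pattern, $\hat p\ge p$, $m_{\hat p}=m_p$, and every $\hat p_{ik}$ is an entry of $p$. The functions $m_p$, with $p$ a pattern, form a basis of the space of all functions on patterns of order $r$, because they are triangular with respect to the entrywise order.

For nonempty $J\subset[n+1]$, let $Q_r(J)$ be the span of the functions $m_p$ such that all $p_{ik}$ lie in $J\cup\{0\}$ and $p_{0,r+1}\ne0$. By the above, the patterns $p$ with these two properties give a basis of $Q_r(J)$. For $r\ge1$ we have $m_p(D_jq)=m_{p'}(q)$, where $p'$ is obtained by merging the indices $j$ and $j+1$, dropping the entry between them and taking maxima of the other entries. Therefore $dQ_r(J)\subset Q_{r-1}(J)$. Put $Q_r=Q_r([n+1])$.

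Let $(C_r(J),\partial)$ be the complex of oriented chains of the simplex with vertex set $J$. We construct linear maps $\rho:Q_r\To C_r([n+1])$ such that
$$\partial\rho=\rho d,\qquad \rho\,Q_r(J)\subset C_r(J)\quad\text{for all }J.$$
For $r=0$, put $\rho(m_p)=[p_{01}]$. Let $r\ge1$, let $m_p$ be a basis element of $Q_r$, and let $S$ be the set of nonzero values among the $p_{ik}$, $i<k$. Then $\rho(dm_p)\in C_{r-1}(S)$. If $r=1$, the coefficients of this chain add up to $0$. If $r\ge2$, it is a cycle, since $\partial\rho d=\rho d^2=0$. A simplex is acyclic, so we can choose $\rho(m_p)\in C_r(S)$ with boundary $\rho(dm_p)$.

If $|J|=r+1$, then $\gamma_J\in Q_r(J)$, and $C_r(J)$ is spanned by the simplex $[J]$. By \eqref{dgamma} and induction on $r$, it follows that $\rho(\gamma_J)=[J]$.

Suppose now that $w_1,\dots,w_{n+1}$ is an exact solution. We claim that $w_j\in Q_{n-1}(J_j)$. If $j\le n$, then $m_p(L_jq)=m_{p^+}(q)$, where $p^+$ has $j+1$ in place of each entry $j$ of $p$. If $j=n+1$, then $m_p(L_jq)$ equals $0$ when some $p_{ik}$ is $n+1$, and equals $m_p(q)$ otherwise. So, by (d), $w_j$ is a linear combination of functions $m_p$ in which no $p_{ik}$ equals $j$. By (c), $w_j$ is unchanged when multiplied by the characteristic function of $\{q:q_{0n}\ge\min J_j\}$. This multiplication replaces $p_{0n}$ by $\max(p_{0n},\min J_j)$, which proves the claim.

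Hence $\rho(w_j)$ is a multiple of $[J_j]$. By (a), its boundary is $\partial[J_j]\ne0$, so $\rho(w_j)=[J_j]$. The simplices $[J_j]$ are linearly independent, and this contradicts (b).
\end{proof}

To an $R$-pattern $q$ of order $r$ we associate a random element $Y^q=(Y^q_0,\dots,Y^q_{r+1})$ of $\Omega^{r+2}$. For each $s\in[R]$ and each class of the relation $q_{ik}\ge s$, we toss a fair coin, all tosses being independent. The result is the $s$-th digit of $Y^q_i$ for every $i$ in that class. For $f\in V_r$, put
$$\bar f(q)=\E f(Y^q).$$
Clearly, $\overline{df}=d\bar f$. A frame with entries in $[R-1]$ is completed by $t_{n+1}=R$. It turns each $(n+1)$-pattern $q$ into the $R$-pattern $t(q)$ with entries $t_{q_{ik}}$, and $t(D_jq)=D_jt(q)$.

\begin{lem}\label{energy}
Let $f\in V_{n-1}$, let $q$ be an $(n+1)$-pattern of order $n-1$, and let $j\in[n]$. If $t^1,\dots,t^N$ come from $j$-separated frames in $[R-1]$, then
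$$\sum_{l=1}^N\big|\bar f(t^l(q))-\bar f(t^l(L_jq))\big|\le(n+1)\sqrt N\,\|f\|.$$
\end{lem}

\begin{proof}
We may assume that $f=f_0\otimes\dots\otimes f_n$ with $|f_i|\le1$. Write $a_l=t^l_{j-1}$ and $b_l=t^l_j$, and let $Y^l$ and $Z^l$ be the random elements associated to $t^l(q)$ and $t^l(L_jq)$. The number $T=t^l_{j+1}$ does not depend on $l$.

Let $B$ be a class of the relation $q_{ik}\ge j+1$, and pick $i_B\in B$. The points $Y^l_i$, $i\in B$, share their first $T$ digits. Their joint law does not depend on $l$, and it is also the joint law of the points $Z^l_i$, $i\in B$. So the function
$$g_B(y)=\E\Big[\prod_{i\in B}f_i(Y^l_i)\ \Big|\ Y^l_{i_B}|T=y|T\Big],\qquad y\in\Omega,$$
does not depend on $l$, and $|g_B|\le1$.

Let $E_s$ be the operator on $L_2(\Omega)$ that averages over the digits after the $s$-th. Different classes $B$ use independent tosses after the level $b_l$ in $Y^l$, and after the level $a_l$ in $Z^l$. Hence
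$$\bar f(t^l(q))=\E\prod_B(E_{b_l}g_B)(Y^l_{i_B}),\qquad
\bar f(t^l(L_jq))=\E\prod_B(E_{a_l}g_B)(Z^l_{i_B}).$$
The first $a_l$ digits of $Y^l$ and of $Z^l$ have the same joint law, so $Z^l$ can be replaced by $Y^l$ in the second formula. Each $Y^l_i$ is uniformly distributed, and therefore
$$\big|\bar f(t^l(q))-\bar f(t^l(L_jq))\big|\le\sum_B\|E_{b_l}g_B-E_{a_l}g_B\|_2 .$$
The intervals $[a_l,b_l]$ are disjoint, so for a fixed $B$ the functions $E_{b_l}g_B-E_{a_l}g_B$ are orthogonal, and the squares of their norms add up to at most $1$. There are at most $n+1$ classes, and the Cauchy--Schwarz inequality gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
Take $\varepsilon$ from Lemma~\ref{canon}, and let $\nu$ be the number of $(n+1)$-patterns of order $n-1$. Choose positive integers $G$ and $N$ with
$$(C+n)2^{-G}\le\varepsilon,\qquad \varepsilon\sqrt N>\nu(n+1)C.$$
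Let $M$ be given by Lemma~\ref{free}. Put $L=\{G,2G,\dots,MG\}$ and $R=(M+1)G$.

Suppose that a family $(v_\sigma)$ satisfies (1)--(5). For a frame in $L$ and $j\in[n+1]$, put
$$\sigma_j=\{z_i:i\in J_j\},\qquad w_j(q)=\bar v_{\sigma_j}(t(q)).$$
For $j\in[n]$, let $\mathcal E_j$ consist of the frames for which $|w_j(q)-w_j(L_jq)|>\varepsilon$ for some $q$. Frames that are $j$-separated have the same set $\sigma_j$. If $\mathcal E_j$ contained $N$ of them, then (1) and Lemma~\ref{energy}, summed over $q$, would give $N\varepsilon\le\nu(n+1)\sqrt N\,C$, which is false. So Lemma~\ref{free} provides a frame that lies in no $\mathcal E_j$. We check that its functions $w_j$ satisfy (a)--(d) up to $\varepsilon$, contrary to Lemma~\ref{canon}.

Let $Y=Y^{t(q)}$. If $q_{ik}\ge s$, where $s\in[n+1]$, then $Y_i|z_s=Y_k|z_s$ surely. If $q_{ik}<s$, then this event has probability at most $2^{-(z_s-t_{s-1})}\le2^{-G}$. It follows that
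$$|\bar c_{\sigma_j}(t(q))-\gamma_{J_j}(q)|\le2^{-G}.$$
Thus (2) gives (a) with an error of at most $n2^{-G}$. In the same way, (1) and (4) give (c) with an error of at most $C2^{-G}$. Equation (b) follows from (3).

For $j\le n$, equation (d) holds up to $\varepsilon$ by the choice of the frame. Finally, let $j=n+1$. We have $\max\sigma_j=z_n<t_n$, so by (5) the value $v_{\sigma_j}(Y)$ depends only on $Y_0|t_n,\dots,Y_{n-1}|t_n$ and $Y_n$. The joint law of these variables does not change when $q$ is replaced by $L_{n+1}q$. So (d) holds exactly in this case.
\end{proof}

\section{Separable uniform algebras}\label{sep}

In this section $A$ is a uniform algebra on a compact metric space $K$, with Choquet boundary $P$. We consider the module $X=\ell_\infty(P)$, with pointwise multiplication, and its bar resolution $(B_r)$. The following estimate shows that the norm of a projection as in Lemma~\ref{proj} must grow with the height of $P$.

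\begin{thm}\label{growth}
Let $n\ge2$, $C>0$ and $R=R(n,C)$. If $P^{(R)}\ne\emptyset$, then every bounded module morphism $\pi:B_{n-1}\To B_{n-1}$ that satisfies \eqref{pi} has norm greater than $2^{-n}C$.
\end{thm}

An element $b\in B_r$ determines a continuous function from $K^{r+1}$ to $X$. We write $b(\mathbf a;x)$ for its value at $\mathbf a\in K^{r+1}$, evaluated at $x\in P$.

\begin{lem}\label{equi}
Let $\pi:B_{n-1}\To B_{n-1}$ be a bounded operator and let $u\in A^{\pt n}$. Then the functions
$$\varphi_{u,x}(\mathbf a)=\pi(u\otimes e_x)(\mathbf a;x),\qquad x\in P,$$
are uniformly equicontinuous on $K^n$.
\end{lem}

\begin{proof}
Otherwise there are $\delta>0$, points $x_i\in P$, and $\mathbf a_i,\mathbf a_i'\in K^n$ whose distance tends to $0$, such that $|\varphi_{u,x_i}(\mathbf a_i)-\varphi_{u,x_i}(\mathbf a_i')|\ge\delta$. Define $\mu_i\in X^*$ by
$$\mu_i(\xi)=\pi(u\otimes\xi)(\mathbf a_i;x_i)-\pi(u\otimes\xi)(\mathbf a_i';x_i).$$
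For each $\xi$, the $X$-valued function given by $\pi(u\otimes\xi)$ is uniformly continuous, so $\mu_i(\xi)\to0$. But $|\mu_i(e_{x_i})|\ge\delta$, which contradicts Phillips' lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Suppose that $2^n\|\pi\|\le C$, and let $0<\eta<2^{-R}$. We shall construct a family $(v_\sigma)$ that satisfies condition (1) of Theorem~\ref{finite}, and conditions (2)--(5) up to $O(\eta)$. Here and below, the constant in $O(\eta)$ depends only on $n$, $R$ and $C$. Since $V_{n-1}$ has finite dimension, a cluster point of these families as $\eta\to0$ satisfies (1)--(5) exactly. This contradicts the choice of $R$.

By induction on $k\in[R]$, we choose for each $s\in\{0,1\}^k$ a point $x_s\in P^{(R-k)}$, open neighborhoods $W_s\subset U_s$ of $x_s$, and a function $u_s\in A$. For $\sigma=\{k_0<\dots<k_r\}$ and a sequence $s$ of length at least $k_r$, we use the notation
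$$u_{s,\sigma}=u_{s|k_0}\otimes\dots\otimes u_{s|k_r}.$$
We begin with any $x_\emptyset\in P^{(R)}$ and with $W_\emptyset=K$. Suppose that the choices have been made up to a level $k<R$. For $s\in\{0,1\}^k$, the point $x_s$ is an accumulation point of $P^{(R-k-1)}$. So we can pick distinct points $x_{s0},x_{s1}\in W_s\cap P^{(R-k-1)}$, with disjoint open neighborhoods $U_{s0},U_{s1}\subset W_s$. By Lemma~\ref{equi}, we can take these neighborhoods so small that the following holds.
\begin{itemize}
\item[$(\star)$] Let $\sigma\in[R]^n$ with $\max\sigma=k$, let $s\in\{0,1\}^k$ and $x\in P$. Then the function $\varphi_{u_{s,\sigma},x}$ oscillates by at most $\eta$ on every product of $n$ sets $U_{s'}$ with $s'\in\{0,1\}^{k+1}$.
\end{itemize}
For $s'\in\{0,1\}^{k+1}$, we then take $u_{s'}\in A$ with $u_{s'}(x_{s'})=\|u_{s'}\|=1$ and $|u_{s'}|\le\eta$ outside $U_{s'}$. Finally, we choose $W_{s'}$ so that $|u_{s'}-1|\le\eta$ on $W_{s'}$.

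The sets $U_s$ of a given level are pairwise disjoint, and $x_y\in W_{y|k}$ for all $y\in\Omega$ and $k\in[R]$. Consequently, for $s\in\{0,1\}^k$ and $y\in\Omega$,
\begin{equation}\label{values}
|u_s(x_y)-1|\le\eta\ \text{ if }y|k=s,\qquad |u_s(x_y)|\le\eta\ \text{ if }y|k\ne s.
\end{equation}
Moreover,
\begin{equation}\label{products}
\|u_{y|k}u_{y|l}-u_{y|l}\|\le2\eta\ \text{ for }k<l,\qquad
\Big\|\sum_{s\in\{0,1\}^k}\pm u_s\Big\|\le2,
\end{equation}
for any choice of signs.

Let $\res:B_r\To V_r$ be given by
$$(\res b)(y_0,\dots,y_{r+1})=b(x_{y_0},\dots,x_{y_r};x_{y_{r+1}}).$$
This operator has norm at most $1$ and commutes with $d$. For $y\in\Omega$, let $M_y$ be the operator of multiplication by the characteristic function of the set where the last variable equals $y$. It also commutes with $d$. We put
\begin{equation}\label{defv}
b_{y,\sigma}=u_{y,\sigma}\otimes e_{x_y},\qquad
v_\sigma=\sum_{y\in\Omega}M_y\res\pi(b_{y,\sigma}),
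\end{equation}
the first for every nonempty $\sigma\subset[R]$ and the second for $\sigma\in[R]^n$. It remains to verify the five conditions.

(1) Let $\sigma=\{k_0<\dots<k_{n-1}\}$, and let $\epsilon_s$ be independent random signs indexed by the nodes $s$ of the tree. Put
\begin{equation}\label{signs}
a_\epsilon=\bigotimes_{j=0}^{n-1}\Big(\sum_{s\in\{0,1\}^{k_j}}\epsilon_su_s\Big),\qquad
g_\epsilon(y)=\prod_{j=0}^{n-1}\epsilon_{y|k_j}.
\end{equation}
Then $\E\,g_\epsilon(y)a_\epsilon=u_{y,\sigma}$, and $\|a_\epsilon\|\le2^n$ by \eqref{products}. The points $x_y$ are distinct. So, for any signs $\theta=(\theta_y)_{y\in\Omega}$, the element
$$b_\theta=\sum_y\theta_yb_{y,\sigma}=\E\Big[a_\epsilon\otimes\sum_y\theta_yg_\epsilon(y)e_{x_y}\Big]$$
has norm at most $2^n$. Now $v_\sigma$ is the average over all $\theta$ of $\big(\sum_y\theta_yM_y\big)\res\pi(b_\theta)$, and $\sum_y\theta_yM_y$ is an isometry of $V_{n-1}$. Hence $\|v_\sigma\|\le2^n\|\pi\|\le C$.

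(2) Since $d\pi=d$, we have $dv_\sigma=d\sum_yM_y\res b_{y,\sigma}$. By \eqref{values}, $\sum_yM_y\res b_{y,\sigma}=c_\sigma+O(\eta)$.

(3) For $\tau\in[R]^{n+1}$, formulas \eqref{values} and \eqref{products} give
$$db_{y,\tau}=\sum_{j=0}^n(-1)^jb_{y,\partial_j\tau}+O(\eta).$$
We apply $M_y\res\pi$, use $\pi d=0$, and sum over $y$.

(4) Let $k=\min\sigma$. Then $b_{y,\sigma}=u_{y|k}\cdot b'$ for some $b'$ of norm at most $1$. Since $\pi$ is a module morphism,
$$|v_\sigma(y_0,\dots,y_{n-1},y)|\le|u_{y|k}(x_{y_0})|\,\|\pi\|.$$
By \eqref{values}, this is $O(\eta)$ if $y_0|k\ne y|k$.

(5) We have $v_\sigma(y_0,\dots,y_{n-1},y)=\varphi_{u_{y,\sigma},x_y}(x_{y_0},\dots,x_{y_{n-1}})$. If $k=\max\sigma<R$, then $u_{y,\sigma}=u_{y|k,\sigma}$ and $x_{y_i}\in U_{y_i|(k+1)}$, so the condition follows from $(\star)$.
\end{proof}

Theorem~\ref{growth} and Lemma~\ref{proj} together give the following.

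\begin{cor}\label{module}
If $P$ has infinite height, then $\hd_A\ell_\infty(P)=\infty$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $P$ is uncountable. Its condensation points form a nonempty set without isolated points, so $P$ and $K$ have infinite height. By Corollary~\ref{module}, $\dg A=\db A=\infty$.

Suppose now that $P$ is countable, and let $x\in K$. A representing measure $\mu$ for $x$ carried by $P$ has an atom $p$. If $f\in A$ peaks at $p$, then
$$f(x)^k=\int f^k\,d\mu\longrightarrow\mu(\{p\})>0,$$
which forces $x=p$. Thus $K=P$ is countable, and $A=C(K)$ by Rudin's theorem that a countable compact space carries no other uniform algebra \cite{Ru}. If $K$ has infinite height, Corollary~\ref{module} applies again. If $K$ is infinite and has finite height, we use \eqref{tab}. If $K$ is finite, then $A$ is a finite-dimensional semisimple algebra, and both dimensions are $0$.
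\end{proof}

\section{The bidimension of nonseparable algebras}

We now prove Theorem~\ref{bidim}. Metrizability was used in the proof of Theorem~\ref{growth} only through Lemma~\ref{equi}, and that lemma is not needed for a bimodule morphism.

Let $A$ be a uniform algebra on a compact Hausdorff space $K$, whose Choquet boundary $P$ has infinite height. Suppose that $\db A<n$ for some $n\ge2$. Let $(B_r)$ be the bar resolution of $X=A$, and let $\pi$ be the bimodule morphism given by Lemma~\ref{proj}. Put $C=2^n\|\pi\|$ and $R=R(n,C)$.

We repeat the construction of Section~\ref{sep} with two changes. In \eqref{defv} we take
$$b_{y,\sigma}=u_{y,\sigma}\otimes1,$$
and in $(\star)$ we take $\varphi_{u,x}(\mathbf a)=\pi(u\otimes1)(\mathbf a;x)$. At each step only finitely many tensors $u$ are involved, and each $\pi(u\otimes1)$ is a continuous function on the compact space $K^{n+1}$. So $(\star)$ can still be arranged by taking small neighborhoods. Conditions (2), (4) and (5) are verified exactly as before.

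For (1), the elements defined in \eqref{signs} satisfy
$$v_\sigma=\E\Big[\Big(\sum_yg_\epsilon(y)M_y\Big)\res\pi(a_\epsilon\otimes1)\Big],$$
so $\|v_\sigma\|\le2^n\|\pi\|=C$. For (3), let $\tau\in[R]^{n+1}$ and $k=\max\tau$. By \eqref{products},
$$db_{y,\tau}=\sum_{j=0}^{n-1}(-1)^jb_{y,\partial_j\tau}+(-1)^nb_{y,\partial_n\tau}\cdot u_{y|k}+O(\eta).$$
The map $\pi$ commutes with right multiplication by $u_{y|k}$. After applying $M_y\res$, this multiplication becomes multiplication by the number $u_{y|k}(x_y)=1+O(\eta)$. So (3) holds up to $O(\eta)$, and letting $\eta\to0$ we again contradict Theorem~\ref{finite}. Hence $\db A=\infty$.

The Choquet boundary of $\ell_\infty$ is $\beta\mathbb N$, which contains the perfect set $\beta\mathbb N\setminus\mathbb N$. For $L_\infty[0,1]$ and for $H^\infty$, it is the maximal ideal space of $L_\infty$ of the interval and of the circle respectively, and it has no isolated points. All three have infinite height, which completes the proof. \qed

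\end{document}
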